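\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=3cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\Mbar}{\overline{M}}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\pt}{\operatorname{pt}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Exc}{\operatorname{Exc}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Hom}{\operatorname{Hom}}
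\newcommand{\Proj}{\operatorname{Proj}}

\begin{document}

\title{Quantum periods of varieties of Fano type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
To a variety of Fano type we attach the series that counts rational curves in its smooth locus through a very general point. We prove that this series is holonomic and that its regularization is a $G$-function. Thus every klt Fano variety has a Fuchsian quantum differential equation, even when it has no Gromov--Witten theory. The proof combines an enumerative mirror theorem for resolutions of Gorenstein canonical Fano varieties with a formula for split bundles.
\end{abstract}

\maketitle

\section{Introduction}

For a Fano manifold $X$, the identity component of the $J$-function is the \emph{quantum period}
\[
\sum_\beta p_\beta Q^\beta,\qquad p_0=1,\quad
p_\beta=\bigl\langle \pt\,\psi^{-K_X\cdot\beta-2}\bigr\rangle_{0,1,\beta}.
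\]
It satisfies linear differential equations with polynomial coefficients, because the quantum connection has finite rank and involves only finitely many curve classes. These equations are the basic invariants in the approach to Fano classification through mirror symmetry \cite{CCGGK}.

This argument breaks down beyond Fano manifolds and orbifolds. The Fano varieties produced by the minimal model program have no Gromov--Witten theory in general. On a smooth variety of Fano type, the quantum connection can involve infinitely many classes, and the numbers $p_\beta$ need not count curves \cite{Wu}. For toric manifolds, hypergeometric $I$-functions provide a substitute \cite{Givental:toric}, and Elezi \cite{Elezi}, Brown \cite{Brown} and Iritani--Koto \cite{IK} extended them to projective bundles over a smooth base. It is natural to ask whether every variety of Fano type carries a series with the same finiteness properties. We show that the count of actual rational curves is such a series.

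\subsection{Holonomicity of enumerative periods}

Let $U$ be a smooth quasi-projective variety and let $y\in U$ be very general. The maps $f\colon\PP^1\to U$ of class $\beta$ with $f(\infty)=y$ are given by tuples of polynomials with fixed leading coefficients. Their closure is a cone in a weighted affine space. We write $N_\beta(U)\in\Q_{\ge0}$ for its weighted degree (see \S\ref{subsec:volume}) and set
\[
G_U=\sum_\beta N_\beta(U)Q^\beta .
\]
The definition uses no virtual class and does not depend on a compactification of $U$.

Recall that a normal projective variety $Y$ is of \emph{Fano type} if there is a klt pair $(Y,\Delta)$ with $-(K_Y+\Delta)$ ample.

\begin{theorem}[see \S\ref{sec:Fano_type} for the proof]
\label{thm:main}
Let $U$ be the smooth locus of a variety of Fano type.
\begin{itemize}
\item[(1)] The multivariable series $G_U$ is holonomic.
\item[(2)] The regularized series
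\[
\widehat G_U(t)=\sum_\beta(-K_U\cdot\beta)!\,N_\beta(U)\,t^{-K_U\cdot\beta}
\]
is a $G$-function. In particular, its minimal differential equation is Fuchsian with rational exponents.
\end{itemize}
\end{theorem}

\begin{remark}
The number $N_\beta(U)$ is positive whenever $\beta$ is the class of a free rational curve in $U$. Xu \cite{Xu} recently proved that such curves exist on every klt Fano variety. By Proposition \ref{prop:stabilization}, it follows that $G_U\neq1$ in Theorem \ref{thm:main} whenever $\dim U>0$. We do not use this fact.
\end{remark}

\begin{remark}
For Fano orbifolds, quantum periods are defined by orbifold Gromov--Witten theory; see e.g.\ \cite{OP}. The description of $J$-functions as equivariant volumes of spaces of based maps goes back to Givental \cite{Givental:equivariant} and Braverman \cite{Braverman}. Mandel \cite{Mandel} related the quantum period of a Fano manifold to naive curve counts on the complement of an anticanonical divisor.
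\end{remark}

\subsection{Mirror theorem for resolutions}

Let $Y$ be a Fano variety with Gorenstein canonical singularities. Choose a projective resolution $\rho\colon Z\to Y$ that is an isomorphism over the smooth locus and for which the preimage of the singular locus is a simple normal crossing divisor. Write $K_Z=\rho^*K_Y+D$. Let $E_1,\dots,E_k$ be the \emph{crepant} divisors, that is, the exceptional prime divisors not appearing in $D$.

\begin{theorem}[see \S\ref{sec:mirror} for the proof]
\label{thm:mirror}
Let $p_\beta$ be the point descendants of $Z$.
\begin{itemize}
\item[(1)] If $D\cdot\beta<0$, then $p_\beta=0$.
\item[(2)] There are series $u_i=1+\sum_\gamma c_{i,\gamma}Q^\gamma$ with rational coefficients, where $\gamma$ runs over nonzero effective classes contracted by $\rho$ with $K_Z\cdot\gamma=0$, such that
\[
\sum_{D\cdot\beta=0}p_\beta Q^\beta
=\sum_{D\cdot\beta=0}N_\beta(Z)\,Q^\beta\prod_{i=1}^k u_i^{E_i\cdot\beta}.
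\]
\end{itemize}
\end{theorem}

\begin{remark}
For smooth $Y=Z$ the theorem says that $p_\beta=N_\beta$. The corresponding statement for stable maps is due to Wu \cite{Wu}, who builds on work of Starr and of OpenAI, and our Lemma \ref{lem:dimension} is a version of his dimension count. For semi-Fano toric manifolds, factors of the form $u_i$ appear as open Gromov--Witten potentials in Chan--Lau--Leung--Tseng \cite{CLLT}. The new point is that the correction factorizes in this way with no hypothesis on the fibres of $\rho$.
\end{remark}

\subsection{From resolutions to varieties of Fano type}

Theorem \ref{thm:mirror} identifies the enumerative series, up to a change of variables, with an initial form of the $J$-function of $Z$. The quantum differential equation of $Z$ has infinitely many terms, but its initial form has bounded degree with respect to $-K_Y$. This gives holonomicity in the Gorenstein canonical case.

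For a general variety of Fano type, we compactify the total space of a split bundle on $U$ to a Gorenstein canonical Fano variety, adding only a boundary of codimension at least two. Passing to the total space divides $N_\beta$ by factorials, as in the $I$-functions of \cite{Elezi,Brown,IK}. The construction is suggested by the description of varieties of Fano type through their Cox rings \cite{GOST}.

\begin{remark}
Our results fall short of a full quantum cohomology for singular varieties. We obtain one solution and its differential equations, but no quantum product and no pairing. We also do not prove that these equations are of geometric origin, as mirror symmetry would predict.
\end{remark}

\subsection{Plan of the paper}
In \S\ref{sec:prelim} we define $N_\beta$ and compute it for line bundles. In \S\ref{sec:tails} we show that curves contracted by a resolution contribute local multiplicities. We prove Theorem \ref{thm:mirror} in \S\ref{sec:mirror} and draw its consequences for Gorenstein canonical Fano varieties in \S\ref{sec:canonical}. In \S\ref{sec:Fano_type} we prove Theorem \ref{thm:main}.

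\section{Preliminaries}
\label{sec:prelim}

We work over $\C$, with rational Chow groups. All the smooth varieties $U$ to which we attach a series have finitely generated Picard group, and we regard curve classes as elements of the lattice $\Hom(\Pic U,\Z)$.

\subsection{Free curves}
\label{subsec:free}

A genus-zero stable map $f$ to $U$ is \emph{free} if $f^*T_U$ is globally generated. We use the following standard facts; see \cite[II.3]{Kollar}.
\begin{itemize}
\item[(F1)] The non-free rational curves of bounded degree lie in a proper closed subset. A nonconstant free curve has anticanonical degree at least $2$.
\item[(F2)] Free stable maps form a smooth open substack of the expected dimension. Each evaluation map is smooth on it and on each of its boundary strata.
\item[(F3)] Fix finitely many smooth divisors in $\PP^1\times U$ pulled back from $U$, and countably many closed subsets of codimension at least two. Let $y$ be very general. In each component of the space of maps with $f(\infty)=y$, the graph of a very general member is transverse to the divisors and avoids the subsets.
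\end{itemize}
The last statement follows from the smoothness of $(t,f)\mapsto(t,f(t))$ and generic smoothness.

\subsection{Volumes of spaces of based maps}
\label{subsec:volume}

Let $A$ be a finitely generated graded domain of dimension $k$ with $A_0=\C$. Set
\[
\vol(A)=\lim_{h\to0^+}h^k\sum_{j\ge0}(\dim A_j)\,e^{-jh}.
\]
We use the same notation for the cone $\operatorname{Spec}A$ and extend it linearly to invariant cycles. The following properties are immediate from Hilbert series.
\begin{itemize}
\item[(V1)] The volume is unchanged by a finite birational graded extension.
\item[(V2)] We have $\vol(A[s])=\vol(A)/\deg s$. For a nonzero homogeneous $g\in A$, we have $\vol(\operatorname{div}g)=\deg g\cdot\vol(A)$.
\item[(V3)] If $g_1,\dots,g_k$ is a homogeneous system of parameters, then $\vol(A)\prod_i\deg g_i$ is a positive integer.
\end{itemize}
The $\C^\times$-equivariant integral of $1$ over $\operatorname{Spec}A$ is $\vol(A)z^{-k}$, where $z$ is the equivariant parameter.

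Fix a very general point $y\in U$, and call $f\colon\PP^1\to U$ \emph{based} if $f(\infty)=y$. Let $\cB$ be a component of the space of based maps of class $\beta$. It is smooth of dimension $-K_U\cdot\beta$, and $\C^\times$ acts on it by scaling the coordinate $t$ of $\PP^1$.

Let $M$ be a line bundle on $U$ with a chosen basis of $M_y$, and put $k=M\cdot\beta$. There is a unique isomorphism $f^*M\cong\cO(k)$ taking this basis to $t^k$ at $\infty$. A section $\sigma$ of $M$ therefore pulls back to a polynomial
\[
\sigma_f(t)=\sigma(y)t^k+\sigma_1(f)t^{k-1}+\cdots+\sigma_k(f),
\]
which is zero if $k<0$. Here $\sigma_j$ is a function of weight $j$ on $\cB$.

Let $\phi\colon U\to\PP^m$ be a morphism that is an isomorphism over a neighbourhood of $\phi(y)$ in $\overline{\phi(U)}$. Let $A_\phi(\cB)$ be the graded ring generated by the functions $\sigma_j$, where $\sigma$ runs over the homogeneous coordinates. Since $\phi\circ f$ determines $f$, its fraction field is $\C(\cB)$.

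\begin{lemma}
\label{lem:intrinsic}
For every section $\sigma$ of every line bundle on $U$, the functions $\sigma_j$ are integral over $A_\phi(\cB)$. Hence the normalization of $A_\phi(\cB)$ does not depend on $\phi$.
\end{lemma}
\begin{proof}
Suppose first that $\sigma(y)\ne0$. The closure of $\phi(\operatorname{div}\sigma)$ misses $\phi(y)$. So there is a form $F$ on $\PP^m$ with $F(\phi(y))\neq0$ such that $\sigma$ divides $\phi^*F$. Then $\sigma_f$ divides $(\phi^*F)_f$. The latter has coefficients in $A_\phi(\cB)$, and both have nonzero constant leading coefficient. Hence the roots and the coefficients of $\sigma_f$ are integral.

In general, choose a sufficiently ample $M'$ and sections $\tau$ of $M'$ and $\tau'$ of $M\otimes M'$ that do not vanish at $y$. If $\sigma(y)=0$, the first case applies to $\tau$, $\tau'$ and $\sigma\tau+\tau'$. We recover $\sigma_f$ by subtraction and division by $\tau_f$, whose leading coefficient is a nonzero constant.
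\end{proof}

We define
\[
\vol(\cB)=\vol(A_\phi(\cB)),\qquad N_\beta(U)=\sum_{\cB\text{ of class }\beta}\vol(\cB).
\]
In particular $N_0(U)=1$. These numbers do not depend on the very general point $y$, since any two points that are generic over a countable field of definition are conjugate. By (F3), they are unchanged when we remove a closed subset of codimension at least two from $U$.

\begin{proposition}
\label{prop:bundle}
Let $T\to U$ be the total space of a line bundle $M$. If $M\cdot\beta\ge0$, then
\[
N_\beta(T)=\frac{N_\beta(U)}{(M\cdot\beta)!}.
\]
\end{proposition}
\begin{proof}
Put $k=M\cdot\beta$, and use the base point of $T$ as the basis of $M_y$. A based map to $T$ consists of a based map to $U$ and a monic polynomial $t^k+s_1t^{k-1}+\dots+s_k$. So the components for $T$ are the products $\cB\times\A^k$.

Every line bundle on $T$ comes from $U$. Its sections are polynomials in the tautological section, with coefficients that are sections of line bundles on $U$. By Lemma \ref{lem:intrinsic}, applied on both $T$ and $U$, the normalized ring of $\cB\times\A^k$ is the normalization of $A_\phi(\cB)[s_1,\dots,s_k]$. Since $s_j$ has weight $j$, the formula follows from (V1) and (V2).
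\end{proof}

\begin{example}
\label{exa:toric}
Let $U$ be the smooth locus of a projective toric variety with toric divisors $D_i$. Based maps of class $\beta$ form an open subset of the space of tuples of monic polynomials of degrees $D_i\cdot\beta$. Hence
\[
G_U=\sum_{\beta\,:\,D_i\cdot\beta\ge0\ \forall i}\frac{Q^\beta}{\prod_i(D_i\cdot\beta)!}.
\]
\end{example}

\subsection{Quantum connection and graph spaces}
\label{subsec:GW}

Let $\rho\colon Z\to Y$ be as in Theorem \ref{thm:mirror}. Put $d(\beta)=-\rho^*K_Y\cdot\beta$, so that
\begin{equation}
\label{eq:degree}
-K_Z\cdot\beta=d(\beta)-D\cdot\beta .
\end{equation}
Let $\Lambda$ be the ring of formal series $\sum a_\beta Q^\beta$ over effective classes, with $a_\beta\in\Q$. It is a domain. For a divisor class $\xi$, let $\theta_\xi$ be the derivation $Q^\beta\mapsto(\xi\cdot\beta)Q^\beta$.

Let $\star$ be the small quantum product. It is homogeneous if we use complex degrees on cohomology and set $\deg Q^\beta=-K_Z\cdot\beta$. The fundamental solution $M_Z$ is $\Lambda[z]$-linear and satisfies
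\begin{equation}
\label{eq:M}
M_Z\circ(z\theta_\xi+\xi\star)=(z\theta_\xi+\xi\cup)\circ M_Z ;
\end{equation}
see \cite{Givental:equivariant} or \cite[\S2.2]{IK}. The $H^0$-component of $M_Z(1)$ is
\[
J^0=\sum_\beta p_\beta Q^\beta z^{K_Z\cdot\beta}.
\]

Embed $Y$ in $\PP^m$ by $-rK_Y$, and fix a very general point $y$, which we also view as a point of $Z$. Let $\cG_\beta\subset\Mbar_{0,0}(\PP^1\times Z,(1,\beta))$ be the stack of maps that have no component over $\infty$ and take the value $y$ there. Each of them is the graph of a based map, its \emph{principal component}, with trees attached. The virtual class of $\cG_\beta$ has dimension $-K_Z\cdot\beta$.

Let $\A_d$ be the affine space of $(m+1)$-tuples of polynomials of degree at most $rd$ whose coefficient of $t^{rd}$ is a fixed lift of $y$. Givental's contraction \cite{Givental:equivariant} is an equivariant morphism
\[
\Phi\colon\cG_\beta\to\A_d,\qquad d=d(\beta).
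\]
It takes the tuple representing the principal component and multiplies it by $(t-t_0)^{r\,d(\gamma)}$ for each tree of class $\gamma$ attached at $t_0$. It is proper, since $\cG_\beta$ is set-theoretically the preimage of $\A_d$ in the full graph space. The fixed locus of $\cG_\beta$ is the fibre of $\Mbar_{0,1}(Z,\beta)$ over $y$, with normal Euler class $z(z-\psi)$. Virtual localization \cite{GP} therefore gives
\begin{equation}
\label{eq:p_volume}
p_\beta=\vol\bigl(\Phi_*[\cG_\beta]_{\rm vir}\bigr)\qquad(\beta\ne0).
\end{equation}

\subsection{Holonomic series}
\label{subsec:holonomic}

Let $\Gamma$ be a lattice and let $G=\sum_{\beta\in\Gamma}g_\beta Q^\beta$ be supported in a strictly convex cone. We call $G$ \emph{holonomic} if, for each $\xi\in\Gamma^\vee$, there is a relation
\[
\sum_j a_j\,\theta_\xi^jG=0
\]
with finitely many $a_j\in\Q[\Gamma]$, not all zero.

This property is unaffected by embedding $\Gamma$ in a larger lattice. Indeed, a relation over the larger lattice splits into relations indexed by the cosets of $\Gamma$. For power series it is the usual notion of $D$-finiteness \cite{Lipshitz:Dfinite}, which is preserved by Hadamard products \cite{Lipshitz:diagonal}.

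A series $\sum a_dt^d\in\Q[\![t]\!]$ is a \emph{$G$-function} if it is holonomic and if both $|a_d|$ and the common denominator of $a_0,\dots,a_d$ grow at most exponentially. By theorems of Chudnovsky and Katz, its minimal differential equation is then Fuchsian with rational exponents; see \cite{Andre}.

\section{Vertical tails}
\label{sec:tails}

In this section $\overline W$ is a projective variety of dimension $n$ with Gorenstein canonical singularities. We fix a projective resolution $\rho\colon W\to\overline W$ that is an isomorphism over the smooth locus. We assume that the preimage $\Exc$ of the singular locus is a simple normal crossing divisor.

A \emph{vertical tail} is a nonconstant one-pointed genus-zero stable map to $W$ that is contracted by $\rho$. Its marked point necessarily maps to $\Exc$. A \emph{flag} of a map $f\colon C\to W$ is a smooth point $p\in C$ at which $f$ meets a crepant divisor $E$ transversally, with $f(p)$ on no other component of $\Exc$.

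\subsection{Rigidity}

The following lemma is close in spirit to the wedge argument of de Fernex--Docampo \cite{dFD}.

\begin{lemma}
\label{lem:rigid}
Each crepant divisor $E$ contains a countable union $\Sigma_E$ of proper closed subsets with the following property. Suppose that an unpointed genus-zero stable map is obtained by attaching a vertical tail $T$ at a flag $p\in C$ that maps to $E\setminus\Sigma_E$. Then the node $p$ persists in every deformation over a reduced base.
\end{lemma}
\begin{proof}
These configurations form countably many families of finite type. In each family, those whose node can be smoothed form a closed subset. It suffices to show that this subset does not dominate $E$.

Suppose that it does. Then we find a small ball $B\subset E$, a disc $\Delta$, and a family of stable maps $f\colon\cC\to W$ over $B\times\Delta$ with two properties. Over $(b,0)$ it is a configuration as in the statement whose flag maps to $b$. Over a general point, the node $p$ is smoothed.

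Contract $T$ by stabilizing with respect to auxiliary sections through $C$. This gives a morphism $c\colon\cC\to\overline\cC$ of families of nodal curves, with $c_*\cO=\cO$, that sends $T$ to a smooth point $o$ of its fibre. Let $\cD$ be a small neighbourhood of $o$. It is a manifold of dimension $n+1$, and $\rho\circ f$ descends to a map $\varphi\colon\cD\to\overline W$. Let $\cD_0\subset\cD$ be the hypersurface over $B\times0$. On $\cD_0$, the map $\varphi$ lifts to $g\colon\cD_0\to W$. Since $p$ is a flag and its image sweeps out $B$, the map $g$ is a local isomorphism.

Let $\Omega$ generate the dualizing sheaf of $\overline W$ at $\varphi(o)$. The form $\rho^*\Omega$ is holomorphic, and $\varphi$ lifts to $W$ outside codimension two. Hence $\varphi^*\Omega$ is a holomorphic $n$-form on $\cD$. Its restriction to $\cD_0$ is $g^*\rho^*\Omega$, which does not vanish because $E$ is crepant. The kernel of $\varphi^*\Omega$ is therefore a line field transverse to $\cD_0$. Let $\pi\colon\cD\to\cD_0$ be the retraction along its leaves. Over the smooth locus of $\overline W$ this line field is the kernel of $d\varphi$, so $\varphi=\rho\circ g\circ\pi$. It follows that
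\begin{equation}
\label{eq:factor}
f=g\circ\pi\circ c
\end{equation}
on the irreducible component $\cC_1$ of $c^{-1}(\cD)$ that dominates $\cD$.

Let $T_0\subset T$ be the subtree joined to $C$ through nodes that are generically smoothed. It is nonempty and lies in $\cC_1$, so $f$ is constant on it by \eqref{eq:factor}. By stability, $T_0$ meets the rest of $T$ in at least two nodes, and these persist. Thus the general fibre of $\cC_1$ carries vertical tails at two distinct points, both of which map to $\Exc$. But by \eqref{eq:factor}, this fibre meets $\Exc$ at only one point. This is a contradiction.
\end{proof}

We call a flag \emph{admissible} if it maps to $E\setminus\Sigma_E$.

\subsection{Multiplicities}

Let $R$ be the stack of free stable maps to $W$ with $l$ distinct ordered flags. It is \'etale over the free locus of $\Mbar_{0,0}(W)$, and hence smooth. For nonzero classes $\gamma_1,\dots,\gamma_l$ contracted by $\rho$, put
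\[
R(\gamma)=R\times_{W^l}\prod_{j=1}^l\Mbar_{0,1}(W,\gamma_j).
\]
This stack is proper over $R$, and gluing defines an unramified morphism $\iota\colon R(\gamma)\to\Mbar_{0,0}(W)$.

Let $R^\circ\subset R$ be the largest open substack over which $\iota$ induces an \'etale morphism of reduced stacks. It contains every point whose flags are admissible. Indeed, by Lemma \ref{lem:rigid}, all nearby stable maps retain the $l$ nodes. Their tails are still vertical, so they are attached at the continuations of the flags. Thus $\iota$ is, \'etale locally, a surjective closed immersion there.

We may therefore pull back the virtual class of $\Mbar_{0,0}(W)$ by $\iota$ and push it forward to $R^\circ$. We obtain a class
\[
\mu(\gamma)\in A^{\kappa}(R^\circ),\qquad\kappa=\sum_jK_W\cdot\gamma_j .
\]
It vanishes if $\kappa<0$. If $\kappa=0$, it is a locally constant function on $R^\circ$, whose value at a flagged map $f$ we denote by $\mu(f;\gamma)$. For $l=0$ we have $\mu=1$.

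\begin{lemma}
\label{lem:splitting}
Let $f$ be the union at a node of two free curves $f'$ and $f''$ with smooth domains and admissible flags. Let $\gamma=(\gamma',\gamma'')$ be an assignment of classes to the flags with $\kappa=0$. If $\gamma'$ has total $K_W$-degree zero, then
\[
\mu(f;\gamma)=\mu(f';\gamma')\,\mu(f'';\gamma'').
\]
Otherwise $\mu(f;\gamma)=0$.
\end{lemma}
\begin{proof}
Restrict to the branch of the boundary on which the node persists. By the splitting and forgetful axioms \cite{Behrend}, the virtual class restricts to the product of the virtual classes of the two halves, pulled back to their universal curves and intersected with the diagonal of $W$. The local equation of the node and the two evaluation maps at the node do not involve the tails. So these operations commute with the pushforward that forgets the tails.

Hence $\mu(\gamma)$ restricts to the product of the pullbacks of $\mu(\gamma')$ and $\mu(\gamma'')$. The codimensions of these two classes add up to zero. Unless both are zero, one is negative and that class vanishes.
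\end{proof}

\begin{proposition}
\label{prop:factorization}
There are rational numbers $c_{E,\gamma}$, equal to zero unless $K_W\cdot\gamma=0$, with the following property. Let $f\colon\PP^1\to W$ be free, with admissible flags $p_1,\dots,p_l$ on crepant divisors $E_{(1)},\dots,E_{(l)}$. If $\sum_jK_W\cdot\gamma_j=0$, then
\[
\mu(f;\gamma_1,\dots,\gamma_l)=\prod_{j=1}^lc_{E_{(j)},\gamma_j}.
\]
\end{proposition}
\begin{proof}
We first separate the flags. Choose the coordinate $t$ so that all $p_j$ are finite. For $b_1,b_2\in\A^1\setminus\{p_1,\dots,p_l\}$, consider the genus-zero double cover of $\PP^1$ given by
\[
s^2=(t-b_1)(t-b_2),
\]
together with a point $(p_j,s_j)$ above each $p_j$. Composing with $f$ gives a family of free stable maps with admissible flags. Its base is connected, because moving $b_1$ around $p_j$ changes the sign of $s_j$ alone.

When $b_1=b_2$, the cover consists of two copies of $f$, and every distribution of the flags between the copies occurs. Compare the distribution that puts all flags on the first copy with the one that puts only $p_1$ there. By Lemma \ref{lem:splitting} and induction, $\mu(f;\gamma)$ vanishes unless $K_W\cdot\gamma_j=0$ for all $j$. In that case it equals $\prod_j\mu(f,p_j;\gamma_j)$, where each factor is formed with a single flag.

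It remains to show that $\mu(f,p;\gamma)=\mu(g,q;\gamma)$ for two free curves with admissible flags on the same divisor $E$. The function $\mu$ is constant on each irreducible component of $R^\circ$, and by (F2) each component in question dominates $E$. So we may assume that $f(p)=g(q)$.

Join $p$ and $q$ by a constant component carrying one marked point. This defines a free point $\xi$ of $\ev^{-1}(E)\subset\Mbar_{0,1}(W)$. By (F2), the stack $\ev^{-1}(E)$ is smooth at $\xi$, so $\xi$ lies on a unique irreducible component $S$. Moreover, $S$ is transverse to the boundary strata, and its intersections with them dominate $E$.

Smoothing only the node at $p$, we find in $S$ a union $f'\cup g'$ of small deformations of $f$ and $g$, with an admissible flag on $f'$ close to $p$. By Lemma \ref{lem:splitting}, its multiplicity is $\mu(f,p;\gamma)$. Smoothing only the node at $q$ gives a point of $S$ with multiplicity $\mu(g,q;\gamma)$. Both points lie in the irreducible stack $S\cap R^\circ$, so the two numbers agree. We call this number $c_{E,\gamma}$. If no free curve meets $E$, we put $c_{E,\gamma}=0$.
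\end{proof}

\section{Proof of the mirror theorem}
\label{sec:mirror}

We return to the setting of \S\ref{subsec:GW}. The morphism $Z\to\PP^m$ can serve as $\phi$ in \S\ref{subsec:volume}. Thus a component $\cB$ of based maps to $Z$ of class $\beta_0$ maps birationally onto a cone $\overline\cB\subset\A_{d(\beta_0)}$ of volume $\vol(\cB)$.

\subsection{The image of the graph space}

\begin{lemma}
\label{lem:dimension}
Let $\beta\neq0$ and $d=d(\beta)$. Then $\dim\Phi(\cG_\beta)\le d$. Every component of dimension $d$ is a cone $\overline\cB$ whose class $\beta_0$ satisfies $d(\beta_0)=d$ and $D\cdot\beta_0=0$.
\end{lemma}
\begin{proof}
By (F1), there is a closed subset $B\subset Z$, not containing $y$, that contains the exceptional locus and every non-free rational curve occurring in a stable map of class $\beta$. Consider a point of $\cG_\beta$ whose principal component has class $\beta_0$. This component passes through $y$, so $D\cdot\beta_0\ge0$, and it meets $B$ at finitely many points.

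Let $l$ be the number of trees attached outside $B$. Each of them contains a free curve, which has $d\ge2$ by (F1) and \eqref{eq:degree}. Let $l'$ be the number of remaining trees not contracted by $\rho$. Each of these has $d\ge1$. Hence
\[
d\ge d(\beta_0)+2l+l'.
\]
The image under $\Phi$ is determined, up to finitely many choices, by the principal component and the positions of the first $l$ trees. It therefore varies in a family of dimension at most
\[
-K_Z\cdot\beta_0+l\le d-D\cdot\beta_0-l-l'.
\]
This is at most $d$, and equality forces $D\cdot\beta_0=l=l'=0$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:mirror}}

The virtual class of $\cG_\beta$ has dimension $d-D\cdot\beta$. If $D\cdot\beta<0$, its pushforward vanishes by Lemma \ref{lem:dimension}. Part (1) follows from \eqref{eq:p_volume}.

Suppose that $D\cdot\beta=0$. Then $\Phi_*[\cG_\beta]_{\rm vir}$ is a linear combination of the cones $\overline\cB$ in Lemma \ref{lem:dimension}. We compute the coefficient of $\overline\cB$ at a very general map $f\in\cB$, applying \S\ref{sec:tails} to
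\[
W=\PP^1\times Z,\qquad\overline W=\PP^1\times Y.
\]
Since $D\cdot\beta_0=0$, the curve $f$ meets no exceptional divisor other than the $E_i$. By (F3), its graph meets $\PP^1\times E_i$ in exactly $E_i\cdot\beta_0$ points, all of which are admissible flags.

A point of $\cG_\beta$ above $f$ is obtained by attaching vertical tails, of total class $\beta-\beta_0$, at some of these flags. This total class has $K_Z$-degree zero. The condition $f(\infty)=y$ does not involve the tails and is imposed through a smooth evaluation map on $R$, so it does not change the multiplicities. Thus the coefficient of $\overline\cB$ is the sum of the numbers $\mu$ over all subsets of the flags and all assignments of classes with sum $\beta-\beta_0$.

Put $c_{i,\gamma}=c_{\PP^1\times E_i,\gamma}$. By Proposition \ref{prop:factorization}, this sum is the coefficient of $Q^{\beta-\beta_0}$ in $\prod_iu_i^{E_i\cdot\beta_0}$. Taking volumes and using \eqref{eq:p_volume} proves part (2). \qed

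\begin{example}
Let $Y=\PP(1,1,2)$ and $Z=\mathbb F_2$, with $(-2)$-curve $E$ and fibre $F$. Here $D=0$. Deformation to $\PP^1\times\PP^1$ gives $p_{bE+kF}=1/(b!\,(k-b)!)^2$. Example \ref{exa:toric} gives $N_{bE+kF}(Z)=1/(b!^2(k-2b)!\,k!)$. The terms with $k=1$ force $u=1+q$, where $q=Q^E$. Theorem \ref{thm:mirror} then becomes the identity
\[
\sum_b\binom kb^2q^b=\sum_b\frac{k!}{b!^2\,(k-2b)!}\,q^b(1+q)^{k-2b}.
\]
\end{example}

\section{Gorenstein canonical Fano varieties}
\label{sec:canonical}

We keep the notation of \S\ref{sec:mirror} and let $U$ be the smooth locus of $Y$.

\subsection{The initial form of the quantum differential equation}

\begin{proposition}
\label{prop:holonomic}
The series $G_U$ is holonomic.
\end{proposition}
\begin{proof}
Put
\[
F=\sum_{D\cdot\beta=0}p_\beta Q^\beta,\qquad P=\sum_{D\cdot\beta=0}N_\beta(Z)Q^\beta .
\]
The substitution $\mathfrak s(Q^\beta)=Q^\beta\prod_iu_i^{E_i\cdot\beta}$ is a continuous automorphism of $\Lambda$. It preserves the two gradings $d(\beta)$ and $D\cdot\beta$, and Theorem \ref{thm:mirror} says that $F=\mathfrak s(P)$.

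Fix a divisor class $\xi$ and set $\partial=\mathfrak s\,\theta_\xi\,\mathfrak s^{-1}$. The inverse of $\mathfrak s$ is a substitution of the same form. Hence $\partial Q^\beta=(\tilde\xi\cdot\beta)Q^\beta$ for a divisor class $\tilde\xi$ whose coefficients are elements of $\Lambda$ of degree zero. The vectors
\[
v_j=(z\partial+\tilde\xi\star)^j\,1\in H^{\rm ev}(Z)\otimes\Lambda[z]
\]
are homogeneous and lie in a free module of finite rank over a domain. Cramer's rule gives a nontrivial relation $\sum_ja_jv_j=0$ with homogeneous $a_j\in\Lambda[z]$. Applying $M_Z$ and using \eqref{eq:M}, we obtain $\sum_ja_j(z\partial)^jJ^0=0$.

Now set $z=1$. By homogeneity the $a_j$ are still not all zero, and there is a constant $C$ such that
\begin{equation}
\label{eq:support}
d(\beta)-D\cdot\beta\le C
\end{equation}
for every class $\beta$ occurring in them. Since $d(\beta)\ge0$, the integer $D\cdot\beta$ attains a minimum $\delta$ on these classes. Let $\bar a_j$ be the part of $a_j$ with $D\cdot\beta=\delta$. By Theorem \ref{thm:mirror}(1), the part of $J^0$ of lowest $D$-degree is $F$. Therefore $\sum_j\bar a_j\partial^jF=0$, or equivalently
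\[
\sum_jb_j\,\theta_\xi^jP=0,\qquad b_j=\mathfrak s^{-1}(\bar a_j).
\]

By \eqref{eq:support}, the $b_j$ involve only classes with $d(\beta)\le C+\delta$. Decompose $b_j=\sum_ib_{ji}$ and $P=\sum_dP_d$ according to $d(\beta)$. The finitely many elements $b_{ji}$ form a nonzero solution of the linear system
\[
\sum_{i,j}x_{ji}\,\theta_\xi^jP_{d-i}=0\qquad(d\ge0).
\]
Each $P_d$ is a Laurent polynomial, because based maps to $Y$ of a given degree form a bounded family. So this system is defined over the field of rational functions in $Q$. As it has a nonzero solution in a field extension, it has one in Laurent polynomials. Taking a homogeneous component, we may assume that $x_{ji}$ has $d$-degree $i+i_0$ for a fixed $i_0$. Then $\sum_{i,j}x_{ji}\theta_\xi^j$ is a nonzero operator with Laurent polynomial coefficients that annihilates $P$.

Finally, grade by $\Exc\cdot\beta$, where $\Exc$ is the reduced exceptional divisor. This degree is nonnegative on $P$, and the part of degree zero is $G_U$. The lowest part of our operator therefore annihilates $G_U$. The classes orthogonal to all exceptional divisors form the sublattice $\Hom(\Pic U,\Z)$, so the claim follows from \S\ref{subsec:holonomic}.
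\end{proof}

\subsection{Integrality and growth}

\begin{proposition}
\label{prop:arithmetic}
If $-K_U\cdot\beta=d$, then $d!\,N_\beta(U)$ is an integer. There is a constant $C$ such that the sum of these integers over all such $\beta$ is at most $C^d$.
\end{proposition}
\begin{proof}
We may assume that $d>0$. Let $\cB$ be a component of based maps to $U$ of degree $d$. We claim that the fixed locus of the group $\mu_k$ of $k$th roots of unity in $\overline\cB$ has dimension at most $d/k$.

The cone $\overline\cB$ lies in the image of $\Phi$. So each of its points is uniquely of the form $b(t)^r x(t)$, where $x$ is a tuple without common zeros representing a based map $g$ to $Z$, and $b$ is monic of degree $d-d(g)$. If the point is fixed by $\mu_k$, then $g(t)=h(t^k)$ for a based map $h$, and the zeros of $b$ are $\mu_k$-invariant. The map $h$ varies in dimension at most $d(h)=d(g)/k$. The polynomial $b$ varies in dimension at most $(d-d(g))/k$. This proves the claim.

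Fix a prime $p$, and put $n_j=\lfloor d/p^j\rfloor$. The coordinates whose weights have $p$-adic valuation at most $j$ cut out the fixed locus of $\mu_{p^{j+1}}$, which has dimension at most $n_{j+1}$. Raise these coordinates to powers having a common weight of valuation $j$, and take $n_j-n_{j+1}$ general linear combinations. Doing this for $j=0,1,2,\dots$ produces a homogeneous system of parameters for $\overline\cB$. The product of its degrees has $p$-adic valuation
\[
\sum_jj(n_j-n_{j+1})=\sum_{j\ge1}n_j=v_p(d!).
\]
By (V3), the number $d!\vol(\cB)$ is $p$-integral. Since $p$ is arbitrary, it is an integer.

For the bound, suppose that $Y$ is cut out by forms of degree $\delta$, and put $\ell=rd$. The tuples in $\A_d$ satisfying the equations of $Y$ form a closed subset defined by homogeneous equations of weight at most $\delta\ell$. Based maps to $U$ are open in this subset, so the cones $\overline\cB$ are among its irreducible components.

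Intersect with the equations one at a time. By (V2), the sum of $(\delta\ell)^{\dim V}\vol(V)$ over the irreducible components $V$ never increases. Hence
\[
\sum_\cB\vol(\cB)\le(\delta\ell)^{-d}\left(\frac{(\delta\ell)^\ell}{\ell!}\right)^{m+1}\le\frac{(3\delta)^{(m+1)rd}}{d!}.\qedhere
\]
\end{proof}

\section{Varieties of Fano type}
\label{sec:Fano_type}

Let $Y$ be of Fano type and of positive dimension, with smooth locus $U$. By \cite{BCHM}, it has a small $\Q$-factorialization, which is of Fano type and is a Mori dream space. Passing to it changes $U$ only in codimension at least two. So we assume that $Y$ is $\Q$-factorial. Fix a very ample divisor $A$ and an integer $c>0$ such that the Weil divisor $L=K_Y+cA$ is ample.

\subsection{Compactifying a split bundle}

\begin{proposition}
\label{prop:stabilization}
For some $m\ge1$, the total space $T$ of $\cO(L)\oplus\cO(A)^{\oplus m}$ over $U$ is an open subset of a Gorenstein canonical Fano variety $Y^\natural$, with complement of codimension at least two.
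\end{proposition}
\begin{proof}
Let $\pi\colon T\to U$ be the projection. Then $\pi^*A$ is ample on $T$, and
\[
K_T=\pi^*(K_U-L-mA)=-(c+m)\,\pi^*A .
\]
The section ring $S=\bigoplus_{k\ge0}H^0(T,k\pi^*A)$ is a polynomial ring in $m$ variables of degree one over
\[
S'=\bigoplus_{k\ge0}\ \bigoplus_{j\ge0}H^0(Y,kA-jL),
\]
where $S'$ is graded by $k$. This ring is finitely generated because $Y$ is a Mori dream space, and $S'_0=\C$ because $L$ is ample. Since $S'$ does not depend on $m$, we can choose $m$ so that $c+m$ is divisible by the degrees of a set of generators.

Put $Y^\natural=\Proj S$. It is a normal projective variety on which $\cO(c+m)$ is an ample line bundle, and $T\to Y^\natural$ is an open immersion. If the complement contained a divisor $B$, then for large divisible $k$ the sheaf $\cO(k)(B)$ would have more sections than $\cO(k)$. This contradicts $S_k=H^0(T,k\pi^*A)$. So the complement has codimension at least two, and $-K_{Y^\natural}=\cO(c+m)$ is Cartier and ample.

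It remains to show that $Y^\natural$ is klt, since a klt variety with Cartier canonical divisor is Gorenstein and canonical. Let $\varpi\colon P\to Y$ be the relative $\Proj$ of the reflexive symmetric algebra of $\cO\oplus\cO(-L)\oplus\cO(-A)^{\oplus m}$. It contains $T$. Let $\partial P$ be the sum of its coordinate hyperplanes, so that $K_P+\partial P=\varpi^*K_Y$.

Locally over $Y$, the variety $P$ is a quotient of $\widetilde Y\times\PP^{m+1}$ by a cyclic group acting freely in codimension one, where $\widetilde Y$ is the index-one cover of $L$. Let $(Y,\Delta)$ be klt with $-(K_Y+\Delta)$ ample. Then $(P,\varpi^*\Delta+(1-\varepsilon)\partial P)$ is klt. Its anti-log-canonical divisor is
\[
\varepsilon\,\partial P-\varpi^*(K_Y+\Delta),
\]
which is ample for small rational $\varepsilon>0$. Hence there is a klt pair $(P,\Theta)$ with $K_P+\Theta\sim_\Q0$.

The birational map $P\dashrightarrow Y^\natural$ extracts no divisor. The pushforward of $\Theta$ therefore defines a pair on $Y^\natural$ that is crepant birational to $(P,\Theta)$, and so is klt. As $K_{Y^\natural}$ is Cartier, $Y^\natural$ is klt.
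\end{proof}

\subsection{End of the proof}

We now prove Theorem \ref{thm:main}. Let $U^\natural$ be the smooth locus of $Y^\natural$. Then $\Pic U^\natural=\Pic T=\Pic U$. Propositions \ref{prop:bundle} and \ref{prop:stabilization} give
\begin{equation}
\label{eq:comparison}
N_\beta(U)=(L\cdot\beta)!\,\bigl((A\cdot\beta)!\bigr)^m\,N_\beta(U^\natural).
\end{equation}
Choose ample divisors $A_1,\dots,A_s$ on $Y$ that span $\Pic(U)_\Q$. Embed the lattice of curve classes in $\Z^{s+2}$ by
\[
\beta\longmapsto(A_1\cdot\beta,\dots,A_s\cdot\beta,\ L\cdot\beta,\ A\cdot\beta).
\]
Then $G_{U^\natural}$ becomes a power series, which is holonomic by Proposition \ref{prop:holonomic}. By \eqref{eq:comparison}, the series $G_U$ is its Hadamard product with a holonomic series whose coefficients are products of factorials. This proves part (1).

For part (2), put
\[
d=-K_U\cdot\beta,\qquad d^\natural=-K_{U^\natural}\cdot\beta=d+L\cdot\beta+m\,A\cdot\beta .
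\]
The divisor $-K_Y$ is big, and a curve through a very general point meets a fixed effective divisor nonnegatively. So there is a constant $C$ with $d^\natural\le Cd$ whenever $N_\beta(U)\ne0$. In particular, only finitely many classes contribute to each $d$.

Take a relation $\sum_ja_j\theta_\xi^jG_U=0$ with $\xi=-K_U$. Choose coordinates on the lattice so that all variables but one have $d$-degree zero. Set each variable $x$ of degree zero equal to $1$, one at a time, after dividing the $a_j$ by their highest common power of $x-1$. The relation stays nontrivial, so $\sum_\beta N_\beta(U)t^d$ is holonomic. Its Hadamard product $\widehat G_U$ with $\sum d!\,t^d$ is then holonomic too.

By \eqref{eq:comparison},
\[
d!\,N_\beta(U)=\binom{d^\natural}{d,\ L\cdot\beta,\ A\cdot\beta,\dots,A\cdot\beta}^{-1}d^\natural!\,N_\beta(U^\natural).
\]
Proposition \ref{prop:arithmetic} and the bound $d^\natural\le Cd$ show that the coefficients of $\widehat G_U$ grow at most exponentially. By the same proposition, $d^\natural!\,N_\beta(U^\natural)$ is an integer. By Legendre's formula, the multinomial coefficient divides $\operatorname{lcm}(1,\dots,d^\natural)^{m+1}$. Hence the common denominators also grow at most exponentially, and $\widehat G_U$ is a $G$-function. \qed

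\end{document}
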